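\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\p}{\partial}
\newcommand{\Ub}{\overline{U}}
\newcommand{\dat}{\mathring{\epsilon}}
\newcommand{\seq}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The sharp range of regularity for relativistic Euler flow]{The relativistic Euler equations: The sharp range of regularity for sound waves, vorticity, and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

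\begin{abstract}
Disconzi and Speck split relativistic Euler flow into a wave part and a transport part, and they deduced that for $H^N$ solutions, with $N\geq 3$ an integer, the vorticity and entropy can carry one extra derivative. We determine, up to endpoints, all pairs of regularities that the two parts can have. For an arbitrary equation of state, the equations are locally well-posed with enthalpy and velocity in $H^N$, vorticity in $H^{\sigma-1}$, and entropy in $H^{\sigma}$ whenever $\sigma>5/2$, $N\leq\sigma\leq N+1$, and $N>\max\{2,\frac32+\frac{2}{\sigma+1}\}$. For genuinely nonlinear fluids, they are ill-posed outside the closure of this region. The results also hold in the non-relativistic case, where they show that Q.~Wang's conjecture on well-posedness with velocity in $H^N$ and vorticity in $H^{N-1/2}$ is true for $N>\sqrt{17}/2$ and false for $2<N<\sqrt{17}/2$.
\end{abstract}

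\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:INTRO}

The relativistic Euler equations are the basic model for a perfect fluid in cosmology and astrophysics. Their solutions contain two kinds of motion: sound waves, which travel along the null cones of an acoustical metric, and vorticity and entropy, which are carried by the fluid. Disconzi and Speck \cite{DS} separated the two by rewriting the equations as a system of wave, transport, and div-curl equations. With that system they proved that the transport part can be one degree smoother than the wave part: for integers $N\geq3$, the equations are locally well-posed with enthalpy, velocity, and vorticity in $H^N$ and entropy in $H^{N+1}$.

Our main result extends their theorem to the optimal range of exponents, endpoints aside. Once the two parts are measured separately, one can ask how rough each of them may be. Sound waves alone require velocity in $H^{2+}$ \cite{ST,L}, and vortices alone require vorticity in $H^{3/2+}$ \cite{BL}. It has been expected that these two conditions together suffice \cite{W,AZ,Z}. We find instead the following.
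\begin{quote}
Rough vorticity can guide sound and stop it from dispersing. The two regularities must therefore be traded against each other, along an explicit curve.
\end{quote}
We prove well-posedness on one side of this curve, and our second result is that solutions can fail to exist on the other side. We work on Minkowski spacetime, with spatial manifold $\Sigma=\R^3$ or $\Sigma=\mathbb T^3$. All proofs also cover the non-relativistic compressible Euler equations.

\subsection{Rough statement of the results}
Let $h$, $u$, $s$, and $\varpi$ be the logarithmic enthalpy, the four-velocity, the entropy, and the vorticity.

\begin{definition}[The admissible region]\label{D:REGION}
We set
\begin{align*}
N_*(\sigma)&:=\max\Big\{2,\ \frac32+\frac{2}{\sigma+1}\Big\},\\
\mathscr W&:=\big\{(N,\sigma)\ |\ \sigma>5/2,\ \ N>N_*(\sigma),\ \ N\leq\sigma\leq N+1\big\}.
\end{align*}
\end{definition}

The function $N_*$ decreases from $N_*(5/2)=29/14$ to $N_*(3)=2$. The condition $N\leq\sigma$ is only a normalization, since we always put all of the unknowns in $H^N$. The precise versions of the next statement are Theorems~\ref{T:WP} and \ref{T:IP}.

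\begin{theorem}[The sharp range of regularity (schematic version)]
Let $3/2<N\leq\sigma$, and consider initial data with
\[
(h,u)\in H^N,\qquad \varpi\in H^{\sigma-1},\qquad s\in H^{\sigma}.
\]
If $(N,\sigma)\in\mathscr W$, then the equations are locally well-posed, for every equation of state. If $(N,\sigma)\notin\overline{\mathscr W}$, then they are ill-posed, for every genuinely nonlinear equation of state.
\end{theorem}

\subsection{Connections to earlier work on rough solutions}
In our notation, the classical theory \cite{M} covers $N=\sigma>5/2$, and \cite{DS} covers $\sigma=N+1$ for integers $N\geq3$. For quasilinear wave equations, and hence for irrotational isentropic flow, the works \cite{BC,T,KR} lowered the classical threshold, and Smith--Tataru \cite{ST} reached $N>2$; see \cite{W0} for a second proof. The examples in \cite{L,ACY} show that $N=2$ is ill-posed.

For non-relativistic flow with vorticity, Disconzi--Luo--Mazzone--Speck \cite{DLMS} treated $N>2$, $\sigma=N+1$ under additional H\"older assumptions, and Wang \cite{W} treated isentropic flow with $N>2$, $\sigma>3$. For polytropic gases, Andersson--Zhang \cite{AZ} included the entropy in Wang's range, reached $\sigma=3$ in the isentropic case, and handled $\sigma>5/2$ when $N=5/2$. For relativistic flow, Yu \cite{Y} proved the analog of \cite{DLMS}, and Zhang \cite{Z} proved well-posedness for barotropic power laws with $N>2$, $\sigma\geq3$.

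To our knowledge, no result was available in which $N<5/2$ and $\sigma<3$ hold together. In the relativistic case with dynamic entropy, the only result with $N<5/2$ was \cite{Y}. For $\sigma$ near $5/2$, we lower the best known exponent from $5/2$ to the optimal value $29/14$.

Wang \cite{W} conjectured that non-relativistic isentropic flow is well-posed on the line $\sigma=N+\frac12$ for all $N>2$. This line crosses the curve $N=N_*(\sigma)$ at $N=\sqrt{17}/2\approx2.06$. Thus, for data that differ from a constant by an $L^2$ function, \emph{the conjecture is true for $N>\sqrt{17}/2$ and false for $2<N<\sqrt{17}/2$}. The corresponding expectations in \cite{AZ,Z} fail as well. The assumption $\varpi\in H^2$ made there cannot be lowered if one insists on all $N>2$.

\subsection{Ingredients of the proofs}
\begin{enumerate}
\item (\textbf{A frequency-localized wave-transport formulation}). We split each dyadic piece of the solution with the spectral projections of the first-order system. The acoustic piece solves a wave equation with no source term linear in the derivatives of the vorticity. Splittings of the velocity for this purpose were introduced in \cite{W,Z}. The vorticity and entropy gradient gain a derivative after a paradifferential correction. It plays the role of the modified fluid variables of \cite{DS}, and it resembles Alinhac's good unknown \cite{A}.

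\item (\textbf{Strichartz estimates by positivity}). We give a short proof of a localized version of the Smith--Tataru estimate in three dimensions. We control null cones using the decomposition of the Ricci tensor from \cite{KR} and, as in \cite{ST}, an elliptic equation for the wave fronts. We then use a crude Kirchhoff--Sobolev formula (compare \cite{KR2}) in which all terms are bounded by a single positive operator. No orthogonality of wave packets and no conformal energy is needed.

\item (\textbf{Sound crosses the flow lines}). As in \cite{BC,T,AZ}, we smooth the metric and work on short time intervals. To get the sharp loss, we let the length of the interval depend on the position. Very short intervals are needed only near a few flow lines, and sound spends little time there.

\item (\textbf{A vortical waveguide}). The linear examples of \cite{SS,ST0} trap waves in a harmonic potential. We build such a potential out of a thin jet, and we modulate it along its axis so that the nonlinear steepening of the trapped wave accumulates from one focal period to the next. The profile of the wave then follows Burgers' equation.
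\end{enumerate}

\section{A first-order formulation of the equations and the function spaces}\label{S:SETUP}

In this section, we define the unknowns and isolate the structural properties on which the proofs rest.

\subsection{Notation and conventions}
Greek indices run over $0,1,2,3$ and Latin ones over $1,2,3$. The Minkowski metric is $\eta=\mathrm{diag}(-1,1,1,1)$, and $t=x^0$, $x'=(x^1,x^2)$. We write $\nabla$ for the spatial gradient and $\p$ for the spacetime gradient. In mixed norms $L^pL^q$, the time variable comes first. A \emph{smooth solution} is one that differs from a constant by an element of $C([0,T],H^k)$ for every $k$.

\subsection{The fluid variables and the equations}
Let $H=e^h$ be the enthalpy per particle, and let $u$ be future-directed with $u_\kappa u^\kappa=-1$. The equation of state determines the speed of sound $c(h,s)$ and the temperature $\theta(h,s)$. We assume only that they are smooth on an open set $\mathcal O\subset\R^2$, on which $0<c\leq1$. The equations are (see \cite[Sect.~2]{DS})
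\begin{equation}\label{E:EULER}
u^\kappa\p_\kappa h+c^2\p_\kappa u^\kappa=0,\qquad
u^\kappa\p_\kappa(Hu_\alpha)+\p_\alpha H=\theta\p_\alpha s,\qquad
u^\kappa\p_\kappa s=0 .
\end{equation}

\begin{definition}[The unknowns and the acoustical metric]
We set $V_\alpha:=Hu_\alpha$, $w:=(V_1,V_2,V_3)$, $v^i:=u^i/u^0$, and
\[
U:=(h,w,s),\qquad \B:=\p_t+v\cdot\nabla,\qquad \omega:=\curl w,\qquad \Theta:=(\omega,\nabla s)=:\mathsf D(\nabla)U .
\]
The state space is $\mathcal H:=\{U\,|\,(h,s)\in\mathcal O\}$. We let $g^{\alpha\beta}=g^{\alpha\beta}(U)$ be the positive multiple of $c^2\eta^{\alpha\beta}+(c^2-1)u^\alpha u^\beta$ with $g^{00}=-1$, and we set $\square_g:=g^{\alpha\beta}\p_\alpha\p_\beta$.
\end{definition}

The advantage of these unknowns is that $\mathsf D(\nabla)$ is linear, with constant coefficients.

\begin{remark}[The non-relativistic equations]\label{R:NR}
With $h$ the specific enthalpy and $c>0$, these are $\B h+c^2\dive v=0$, $\B v+\nabla h=\theta\nabla s$, $\B s=0$. In this case we put $w:=v$, $V:=(-h-\frac12|v|^2,v)$, and $g^{-1}:=-\B\otimes\B+c^2\sum_i\p_i\otimes\p_i$, and we read $u^0$ as $1$.
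\end{remark}

\begin{lemma}[Structure of the equations]\label{L:STRUCT}
The equations form a symmetrizable hyperbolic system
\begin{equation}\label{E:SYSTEM}
\p_tU+A^j(U)\p_jU=0,
\end{equation}
and $\B$ is $g$-timelike. For $\xi\neq0$, the matrix $A(U,\xi):=A^j(U)\xi_j$ has the triple eigenvalue $v\cdot\xi$ and two other, simple, eigenvalues $a_\pm$, for which $(-a_\pm,\xi)$ is $g$-null. With $F(U):=(v,\theta/u^0)$ and a constant bilinear map $\mathcal Q$, we have
\begin{equation}\label{E:TRANSPORT}
\B\Theta=\mathcal Q(\Theta,\nabla F(U)).
\end{equation}
Finally, let $\Pi_0(U,\xi)$ be the spectral projection for $v\cdot\xi$, and let $\Pi:=I-\Pi_0$. There are smooth symbols $\mathsf A,\mathsf E$, homogeneous of degree $-1$ in $\xi$, such that
\begin{equation}\label{E:SYMBOLS}
\Pi=\mathsf A(U,\xi)\big(A(U,\xi)-v\cdot\xi\big),\qquad \Pi_0=\mathsf E(U,\xi)\,\mathsf D(\xi).
\end{equation}
\end{lemma}

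\begin{proof}
The symmetrizability and the characteristics are classical; see \cite[Chapter~1]{C} and \cite{M}. Since $\p_\alpha H=-u^\kappa\p_\alpha V_\kappa$, the second equation in \eqref{E:EULER} reads $u^\kappa(\p_\kappa V_\alpha-\p_\alpha V_\kappa)=\theta\p_\alpha s$. Its spatial part is
\begin{equation}\label{E:BERNOULLI}
\p_tw-\nabla V_0+\omega\times v=(\theta/u^0)\nabla s ,
\end{equation}
which also holds in the non-relativistic case. Taking the curl gives $\B\omega=\omega\cdot\nabla v-\omega\dive v+\nabla(\theta/u^0)\times\nabla s$. Together with $\B\nabla s=-(\nabla v^j)\p_js$, this is \eqref{E:TRANSPORT}.

For $\mathsf A$, take the inverse of $A-v\cdot\xi$ on the range of $\Pi$, composed with $\Pi$. Next, \eqref{E:BERNOULLI} can be written as $\B w=\nabla V_0+v^j\nabla w_j+(\theta/u^0)\nabla s$. With $\B s=0$, this gives $\mathsf D(\xi)(A-v\cdot\xi)=0$. As $\mathsf D(\xi)$ has rank three, its kernel is exactly the range of $\Pi$. We can thus take $\mathsf E:=\Pi_0\mathsf D^+$, where $\mathsf D^+$ is the Moore--Penrose inverse.
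\end{proof}

\subsection{The function spaces}
\begin{definition}[The space $X^{N,\sigma}$]
We let $X^{N,\sigma}$ be the space of maps $f:\Sigma\to\R^5$ with finite norm
\[
\|f\|_{X^{N,\sigma}}:=\|f\|_{H^N}+\|\mathsf D(\nabla)f\|_{H^{\sigma-1}} .
\]
\end{definition}

\begin{remark}[Comparison with the vorticity of \cite{DS}]
Let $\varpi^\alpha=-\epsilon^{\alpha\beta\gamma\delta}u_\beta\p_\gamma V_\delta$, and underline spatial parts. The formula for $\p_\alpha V_\beta-\p_\beta V_\alpha$ in \cite[Sect.~4]{DS} gives $\omega=u^0(I-v\otimes v)\underline\varpi+\theta\nabla s\times\underline u$, and $\varpi^0=v\cdot\underline\varpi$. So for $(N,\sigma)\in\mathscr W$ and a constant state $\Ub$, the condition $U-\Ub\in X^{N,\sigma}$ says precisely that, up to constants, $(h,u)\in H^N$, $\varpi\in H^{\sigma-1}$, and $s\in H^\sigma$.
\end{remark}

\section{The main theorems}\label{S:MAIN}

Both of the following theorems hold for \eqref{E:EULER} and for the equations of Remark~\ref{R:NR}.

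\begin{theorem}[Local well-posedness in the admissible region]\label{T:WP}
Let $(N,\sigma)\in\mathscr W$, let $\Ub\in\mathcal H$ be constant, and let $\mathring U\in\Ub+X^{N,\sigma}$ take values in a compact set $\mathfrak K\subset\mathcal H$. Then there exist $T>0$ and a solution with $U(0)=\mathring U$ and
\begin{equation}\label{E:CLASS}
U-\Ub\in C([0,T],X^{N,\sigma}),\qquad \p U\in L^2([0,T],L^\infty).
\end{equation}
It is unique among solutions with $U-\Ub\in C([0,T],H^N)$ and $\p U\in L^1L^\infty$, and it depends continuously on $\mathring U$ in $C([0,T],X^{N,\sigma})$. The norms in \eqref{E:CLASS} are bounded in terms of $\mathfrak K$ and $\|\mathring U-\Ub\|_{X^{N,\sigma}}$. Moreover, for any $(N_0,\sigma_0)\in\mathscr W$ with $N_0\leq N$ and $\sigma_0\leq\sigma$, the time $T$ can be chosen to depend only on $\mathfrak K$ and $\|\mathring U-\Ub\|_{X^{N_0,\sigma_0}}$.
\end{theorem}

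We call a state \emph{genuinely nonlinear} if $1-c^2+c\,\p_hc\neq0$ there. In the non-relativistic case the condition is $1+c\,\p_hc\neq0$, which holds for all polytropic gases.

\begin{theorem}[Ill-posedness outside the admissible region]\label{T:IP}
Let $\Ub=(\bar h,0,\bar s)\in\mathcal H$ be genuinely nonlinear. Let $3/2<N\leq\sigma$ with $(N,\sigma)\notin\overline{\mathscr W}$, and let $\varepsilon>0$.

\noindent\textbf{(A)}. There is a datum in $\Ub+C_c^\infty$ with $\|\mathring U-\Ub\|_{X^{N,\sigma}}\leq\varepsilon$ that has no smooth solution on $[0,\varepsilon]$ with $\sup_t\|U(t)-\Ub\|_{X^{N,\sigma}}\leq1/\varepsilon$.

\noindent\textbf{(B)}. If $\sigma\geq5/2$ and $N<N_*(\sigma)$, then there is a datum with constant entropy and $\|\mathring U-\Ub\|_{X^{N,\sigma}}\leq\varepsilon$ that has no solution in $\Ub+C([0,T],H^N)$, for any $T>0$.
\end{theorem}

\begin{remark}[What is left open]
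We do not decide the borderline cases $N=N_*(\sigma)$ and $\sigma=5/2$. We also make no claim of sharpness for equations of state that are nowhere genuinely nonlinear.
\end{remark}

We prove Theorem~\ref{T:WP} in Sect.~\ref{S:WP}, by combining the energy estimate of Prop.~\ref{P:ENERGY} with the Strichartz estimate of Prop.~\ref{P:FLUIDSTR}. We prove Theorem~\ref{T:IP} in Sect.~\ref{S:IP}.

\section{Preliminary estimates}\label{S:PRELIM}

In this section, we collect some standard tools. The letters $\nu,\lambda$ denote dyadic frequencies $1,2,4,\dots$. We write $f_\nu=P_\nu f$ for the inhomogeneous Littlewood--Paley pieces of $f$, and $f_{\leq\nu}$ for their partial sums. For $\nu\geq2$, we fix a multiplier $\widetilde P_\nu=\widetilde\varphi(D/\nu)$ supported in $\nu/4\leq|\xi|\leq4\nu$, with $\widetilde P_\nu P_\nu=P_\nu$. We set
\[
K_\nu(x):=\nu^3\langle\nu x\rangle^{-10},\qquad m(t):=\|\p U(t)\|_{L^\infty}.
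\]
If $P=\varphi(D/\nu)$ with $\varphi\in C_c^\infty$, then an integration by parts in the kernel gives, for $1\leq q\leq\infty$,
\begin{equation}\label{E:COMM}
\|[P,a]\nabla f\|_{L^q}\lesssim\|\nabla a\|_{L^\infty}\|f\|_{L^q},\qquad\text{and so}\qquad \|[\B,P]f\|_{L^q}\lesssim m\|f\|_{L^q}.
\end{equation}

A \emph{weight} is a sequence with $1\leq e_\nu\leq e_{2\nu}\leq2e_\nu$. For a sequence of functions $f^{(\nu)}$, we put $\seq{f^{(\nu)}}_k^2:=\sum_\nu\nu^{2k}e_\nu^2\|f^{(\nu)}\|_{L^2}^2$. We set $\|f\|_{H^k_e}:=\seq{f_\nu}_k$, and we define $X_e=X_e^{N,\sigma}$ accordingly. For $k>0$, $G$ smooth, and $U$ with values in a compact set, we have
\begin{gather}
\|G(U)-G(\Ub)\|_{H^k_e}\lesssim\|U-\Ub\|_{H^k_e},\qquad
\seq{[P_\nu,G(U)]\nabla U}_k\lesssim m\|U-\Ub\|_{H^k_e},\label{E:MOSER}\\
\nu^k\|[P_\nu,a]\nabla f\|_{L^2}\lesssim\|\nabla a\|_{L^\infty}\|f\|_{H^k}+\|f\|_{L^\infty}\|\nabla a\|_{H^k}.\label{E:KP}
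\end{gather}
These follow from Bony's decomposition; see \cite[Chapter~2]{BCD}. The weight does not affect the proofs, because the ratios of consecutive terms of $\nu^ke_\nu$ lie in $[2^k,2^{k+1}]$.

\begin{lemma}[Calculus at a single frequency]\label{L:CALC}
Let $\mathsf a(U,\xi)$ be smooth and homogeneous of degree $k$ in $\xi$. For a field $U$ with values in a compact set, let $\mathsf a_\nu(U)$ be the operator with symbol $\mathsf a(U(t,x),\xi)\widetilde\varphi(\xi/\nu)$. Then $|\mathsf a_\nu(U)f|\lesssim\nu^kK_\nu*|f|$. Moreover, in the operator norm of any $L^q$,
\begin{gather*}
\|[\p,\mathsf a_\nu(U)]\|\lesssim\nu^k\|\p U\|_{L^\infty},\qquad
\|[a,\mathsf a_\nu(U)]\|\lesssim\nu^{k-1}\|\nabla a\|_{L^\infty},\\
\|\mathsf a_\nu(U)-\mathsf a_\nu(U')\|\lesssim\nu^k\|U-U'\|_{L^\infty},
\end{gather*}
where $a$ is any scalar function.
\end{lemma}

\begin{proof}
The kernel of $\mathsf a_\nu(U)$ is $\nu^{k+3}\mathsf k(U(t,x),\nu(x-y))$, where $\mathsf k$ is smooth in its first argument and Schwartz in its second. All four bounds can be read off from this.
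\end{proof}

\section{Transport equations and the gain in regularity}\label{S:TRANSPORT}

In this section, we show that the extra regularity of $\Theta$ persists as long as $m$ is integrable in time. The obstacle is that \eqref{E:TRANSPORT} couples low frequencies of $\Theta$ to high frequencies of $\nabla U$, which lie only in $H^{N-1}$. We remove these terms by writing the acoustic part of $U$ as a $\B$-derivative.

\begin{proposition}[Energy estimates and the modified transport variable]\label{P:ENERGY}
Let $2<N\leq\sigma\leq N+1$, and let $e$ be a weight. Let $U$ be a smooth solution on $[0,T]$, $T\leq1$, with values in a compact set $\mathfrak K\subset\mathcal H$. Then there is a function $\Theta^\sharp$ such that
\begin{gather}
\sup_t\|U(t)-\Ub\|_{X_e}+\|\Theta^\sharp(0)\|_{H^{\sigma-1}_e}+\int_0^T\seq{\B\Theta_\nu^\sharp}_{\sigma-1}\,dt\lesssim\|U(0)-\Ub\|_{X_e},\label{E:ENERGY}\\
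\|\Theta_\nu-\Theta^\sharp_\nu\|_{L^\infty}\lesssim\nu^{-1}m.\label{E:CORRECTOR}
\end{gather}
The constants depend only on $N$, $\sigma$, $\mathfrak K$, $\|\Theta(0)\|_{L^\infty}$, and $\|m\|_{L^1}$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{E:LOCALIZED}
\B U_\nu+(A^j-v^j)\p_jU_\nu=-[P_\nu,A^j(U)]\p_jU .
\end{equation}
By \eqref{E:MOSER}, the $L^2$ estimate for symmetric systems, and Gronwall's inequality, $\|U(t)-\Ub\|_{H^N_e}\lesssim\|U(0)-\Ub\|_{H^N_e}$. By \eqref{E:TRANSPORT}, $\|\Theta\|_{L^\infty}\lesssim1$. Below, $O_k$ denotes a sequence with $\seq{\cdot}_k\lesssim(1+m)\|U(t)-\Ub\|_{X_e}$, and $F_\nu:=P_\nu F(U)$.

\smallskip
\noindent$\bullet$ \textbf{An antiderivative of $F_\nu$ along the flow}. For $\nu\geq64$, set
\[
Y^{(\nu)}:=\widetilde P_\nu\,(iF'\mathsf A)_\nu(U)\,U_\nu .
\]
We commute $\B$ with $(iF'\mathsf A)_\nu(U)$ using Lemma~\ref{L:CALC}, and we then use \eqref{E:LOCALIZED}, \eqref{E:MOSER}, and \eqref{E:SYMBOLS}. This gives
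\begin{align*}
\B\big\{(iF'\mathsf A)_\nu(U)U_\nu\big\}&=(F'\Pi)_\nu(U)U_\nu+O_{N+1}\\
&=F'(U)U_\nu+i(F'\mathsf E)_\nu(U)\Theta_\nu+O_{N+1}=F'(U)U_\nu+O_\sigma ,
\end{align*}
where we used $\sigma\leq N+1$. By \eqref{E:MOSER}, $\nabla F_\nu=\nabla(F'(U)U_\nu)+O_N$, and thus $F_\nu=\widetilde P_\nu(F'(U)U_\nu)+O_{N+1}$. Applying \eqref{E:COMM} to $\widetilde P_\nu$ and to $\nu^{-1}\nabla\widetilde P_\nu$, we conclude that
\begin{equation}\label{E:ANTIDER}
\B Y^{(\nu)}=F_\nu+O_\sigma,\qquad \B\nabla Y^{(\nu)}=\nabla F_\nu+O_{\sigma-1}.
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The correction}. Let $Y_v^{(\nu)}$ be the components of $Y^{(\nu)}$ that correspond to $v$, and define
\begin{align*}
M^{(\nu)}&:=\mathcal Q(\Theta_{\leq\nu/64},\nabla F_\nu)-v_\nu\cdot\nabla\Theta_{\leq\nu/64},\\
\Xi^{(\nu)}&:=\mathcal Q(\Theta_{\leq\nu/64},\nabla Y^{(\nu)})-Y_v^{(\nu)}\cdot\nabla\Theta_{\leq\nu/64},\qquad
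\Theta^\sharp:=\Theta-\sum_{\nu\geq64}\Xi^{(\nu)} .
\end{align*}
Both $M^{(\nu)}$ and $\Xi^{(\nu)}$ have frequency comparable to $\nu$, and $\|\Xi^{(\nu)}\|_{L^q}\lesssim\|U_\nu\|_{L^q}$. This proves \eqref{E:CORRECTOR}, as well as
\begin{equation}\label{E:COMPARE}
\|\Theta-\Theta^\sharp\|_{H_e^{\sigma-1}}\lesssim\|U-\Ub\|_{H^N_e}.
\end{equation}
Now apply $P_\nu$ to \eqref{E:TRANSPORT}, and expand $\mathcal Q(\Theta,\nabla F)$ and $v\cdot\nabla\Theta$ dyadically. Apart from $v\cdot\nabla\Theta_\nu$ and the terms $M^{(\nu')}$, everything is bounded in $L^2$ by $(1+m)\sum_{\nu'\gtrsim\nu}\|\Theta_{\nu'}\|_{L^2}$, in view of \eqref{E:COMM}. Hence
\[
\B\Theta_\nu=P_\nu\sum_{\nu'}M^{(\nu')}+O_{\sigma-1}.
\]
By \eqref{E:TRANSPORT} and \eqref{E:COMM}, $\|\B\nabla^j\Theta_{\leq\nu/64}\|_{L^\infty}\lesssim\nu^jm$ for $j=0,1$. So \eqref{E:ANTIDER} gives $\B\Xi^{(\nu)}=M^{(\nu)}+O_{\sigma-1}$. Subtracting and using \eqref{E:COMM} once more, we obtain $\B\Theta^\sharp_\nu=O_{\sigma-1}$. The estimate \eqref{E:ENERGY} follows from the $L^2$ estimate for $\B$, \eqref{E:COMPARE}, and Gronwall's inequality.
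\end{proof}

\section{Wave equations}\label{S:WAVE}

In this section, we extract the part of $U_\nu$ that solves a wave equation with purely quadratic sources.

\subsection{The small-data setting}\label{SS:SMALL}
Here and in Sect.~\ref{S:FLUIDSTR}, we assume that $\Sigma=\R^3$ and
\begin{equation}\label{E:BASE}
N_*(\sigma)<N<5/2<\sigma<3 .
\end{equation}
We consider a smooth solution on $[0,1]$ with values in a small fixed ball about $\Ub$, such that
\begin{equation}\label{E:BOOT}
\|m\|_{L^2}\leq1,\qquad \dat:=\|U(0)-\Ub\|_{X^{N,\sigma}}\ll1 .
\end{equation}
By Prop.~\ref{P:ENERGY}, $\|U(t)-\Ub\|_{X^{N,\sigma}}+\|\p U(t)\|_{H^{N-1}}\lesssim\dat$. A linear change of spacetime coordinates that fixes $t$ preserves the properties listed in Lemma~\ref{L:STRUCT}. We use one to arrange that $g(\Ub)=\eta$. Then $|g-\eta|\lesssim\dat$, and since $\B$ is timelike, $|v|\leq\bar v$ for a constant $\bar v<1$. All constants are uniform for $\Ub$ in compact sets.

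\subsection{The wave part of the solution}
\begin{definition}[Wave part and transport part]
For $\nu\geq2$, we write $U_\nu=W_\nu+Z_\nu$, where
\[
W_\nu:=\widetilde P_\nu\,\Pi_\nu(U_{\leq\nu})U_\nu,\qquad Z_\nu:=\widetilde P_\nu\,(\Pi_0)_\nu(U_{\leq\nu})U_\nu .
\]
\end{definition}

\begin{proposition}[Wave equations at a single frequency]\label{P:WAVE}
For $\nu\geq2$, we have
\begin{gather}
\|\p W_\nu\|_{L^2}\lesssim\dat\nu^{1-N},\qquad\|\p W_\nu\|_{L^\infty}\lesssim m,\qquad|Z_\nu|\lesssim\nu^{-1}K_\nu*|\Theta_\nu|,\label{E:WZ}\\
\|\square_gW_\nu\|_{L^2}\lesssim\dat m\nu^{1-N},\qquad\|\square_gW_\nu\|_{L^\infty}\lesssim m^2,\label{E:BOXW}\\
|\square_gU_\nu|\lesssim\nu K_\nu*|\Theta_\nu|+m^2 .\label{E:BOXU}
\end{gather}
\end{proposition}

\begin{proof}
We first note that for $\nu\geq1$,
\begin{equation}\label{E:LOW}
\|\p U_{\leq\nu}\|_{L^\infty}\lesssim\min\{m,\nu^{1/2}\},\qquad\|\p^2U_{\leq\nu}\|_{L^\infty}\lesssim\nu m .
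\end{equation}
Both are Bernstein inequalities. For $\p_t^2$, we use $\p_t^2U=-\p_j(A^j\p_tU)+O(|\p U|^2)$ and $\||\p U|^2\|_{L^3}\lesssim m$. The bounds \eqref{E:WZ} follow from \eqref{E:LOW}, Lemma~\ref{L:CALC}, and $\Pi_0=\mathsf E\mathsf D$.

Let $\mathrm{Err}$ denote any term obeying the two bounds claimed in \eqref{E:BOXW}. We differentiate \eqref{E:SYSTEM} and apply $P_\nu$. By \eqref{E:COMM}, \eqref{E:KP}, and the product estimate in $H^{N-1}\cap L^\infty$, we get $(\p_t+A^j\p_j)\p U_\nu=\mathrm{Err}$. Using this to eliminate time derivatives, we find that
\[
\square_gU_\nu=-\mathsf p(U,D)U_\nu+\mathrm{Err},\qquad \mathsf p:=-A(U,\xi)^2-2g^{0j}\xi_jA(U,\xi)+g^{jk}\xi_j\xi_k .
\]
Since $(-a_\pm,\xi)$ is null, $\Pi\mathsf p=\mathsf p\Pi=0$. Thus $\mathsf p=\mathsf p\mathsf E\mathsf D$, which proves \eqref{E:BOXU}.

Finally, since $g^{00}$ is constant, each variable coefficient of $\square_g$ multiplies at least one spatial derivative. So \eqref{E:COMM}, \eqref{E:LOW}, and Lemma~\ref{L:CALC} give
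\[
\square_gW_\nu=\widetilde P_\nu\Pi_\nu(U_{\leq\nu})\square_gU_\nu+\mathrm{Err}=-\widetilde P_\nu(\Pi\mathsf p)_\nu(U)U_\nu+\mathrm{Err}=\mathrm{Err},
\]
where we also used $|U-U_{\leq\nu}|\lesssim m/\nu$.
\end{proof}

\section{A Strichartz estimate from the geometry of null cones}\label{S:CONES}

This section is purely linear and does not refer to the fluid. Our goal is the following proposition.

\begin{proposition}[Strichartz estimate on a unit box]\label{P:STR}
Let $0<\epsilon<1$, let $\Lambda$ be sufficiently large depending on $\epsilon$, and set $\delta:=\Lambda^{-\epsilon}$. Let $g$ be a smooth metric on $[0,2]\times\{|x|\leq9\}$ with $g^{00}=-1$ and
\begin{equation}\label{E:HYP}
|g-\eta|\leq\delta,\qquad\|\p g\|_{L^2L^\infty}\leq\delta,\qquad\int_\gamma|\square_gg^{\alpha\beta}|\,dt\leq\delta,\qquad\|g\|_{C^3}\leq\Lambda,
\end{equation}
where $\gamma$ is any null geodesic in the box. Then every smooth $\phi$ with compact support in $[0,2)\times\{|x|\leq3\}$ satisfies
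\[
\|\phi\|_{L^2L^\infty}\leq\Lambda^{\epsilon}\|\square_g\phi\|_{L^2L^2}+\Lambda^{-2}\|\phi\|_{C^3}.
\]
\end{proposition}

In this section only, $m(t):=\|\p g(t)\|_{L^\infty}$. We define the continuous functions
\[
m^*(t):=\sup_{0\leq t'<t}\frac1{t-t'}\int_{t'}^tm,\qquad b(t):=\Lambda^{\epsilon/4}(m^*(t)+\delta).
\]
Then $m\leq m^*$, and the maximal inequality gives $\|b\|_{L^2}\leq\delta^{1/2}$.

\subsection{Control of the cones}
Fix a vertex $p=(t_p,x_p)$ with $|x_p|\leq3$, and put $r:=t-t_p$. For $\vartheta\in\mathbb S^2$, let $(t,\gamma(t,\vartheta))$ be the future null geodesic from $p$ whose initial velocity points along $\vartheta$. Let $S_t:=\gamma(t,\mathbb S^2)$, with induced metric $a$. Let $L:=\p_t+\dot\gamma\cdot\nabla$, and let $\chi(X,Y):=g(\mathbf D_XL,Y)$ for $X,Y$ tangent to $S_t$. Here $\mathbf D$ is the connection of $g$. The geodesic equation gives $|\ddot\gamma|\lesssim m$ and $\mathbf D_LL=O(m)L$.

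Suppose that an upper cap of the cone is a graph $x^3=\psi(t,x')$ of bounded slope. Since the cone is null,
\begin{equation}\label{E:HJ}
\p_t\psi+\mathsf H\big(g(t,x',\psi),\nabla\psi\big)=0,
\end{equation}
where $\mathsf H(g,\pi)$ is smooth and $\mathsf H(\eta,\pi)=-\sqrt{1+|\pi|^2}$. The generators are the characteristics $\dot x'=\mathsf H_\pi$. In the frame $e_A=\p_A+(\p_A\psi)\p_3$, $A=1,2$, we have
\begin{equation}\label{E:CHI}
\chi_{AB}=-\mathsf n\,\p_A\p_B\psi+O(m),\qquad \mathsf n:=g(L,\p_3).
\end{equation}
Both $\mathsf n>0$ and $a_{AB}$ are smooth functions of $(g,\nabla\psi)$.

\begin{lemma}[The wave fronts are almost round]\label{L:CONE}
For $t_p<t\leq2$, the map $\vartheta\mapsto r^{-1}(\gamma(t,\vartheta)-x_p)$ is $O(\delta^{1/2})$-close to the identity in $C^1(\mathbb S^2)$, and
\begin{equation}\label{E:ROUND}
|\chi-a/r|\leq b(t).
\end{equation}
\end{lemma}

\begin{proof}
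For $r\leq r_0:=\Lambda^{-10}$, we rescale by $r$ and compare with the constant metric $g(p)$. This gives $|\chi-a/r|\lesssim m+r\Lambda\ll b$ and $|\nabla^3\psi|\lesssim r^{-2}$. By continuity, it now suffices to assume \eqref{E:ROUND} up to time $t$ and to improve it by a factor of two.

\smallskip
\noindent$\bullet$ \textbf{Closeness in $C^1$}. The field $J=\p_\vartheta\gamma$ commutes with $L$. The vector $\mathbf D_JL$ is tangent to the cone, and its $t$-component is $O(m|J|)$. Hence $\dot J=J/r+O(b|J|)$, which gives the first claim. In particular, after any rotation, the upper cap of $S_t$ over $|x'-x_p'|\leq r/2$ is a graph.

\smallskip
\noindent$\bullet$ \textbf{The trace}. Let $\Gamma_\alpha:=g_{\alpha\kappa}g^{\mu\nu}\Gamma^\kappa_{\mu\nu}$. The coordinate formula for the Ricci tensor gives
\[
\mathrm{Ric}(L,L)=-\tfrac12L^\alpha L^\beta\square_gg_{\alpha\beta}+L(L^\alpha\Gamma_\alpha)+O(m^2).
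\]
We insert this into the Raychaudhuri equation $L\tr\chi=-|\chi|^2+O(m)\tr\chi-\mathrm{Ric}(L,L)$. For $z:=\tr\chi-2/r+L^\alpha\Gamma_\alpha$, we get
\[
Lz+\tfrac2rz=O\big(|\square_gg|+b^2+m/r\big).
\]
Integrating $L(r^2z)$ from the vertex and using \eqref{E:HYP}, we obtain
\begin{equation}\label{E:TRACE}
|\tr\chi-2/r|\lesssim m^*+\delta .
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{A crude bound for third derivatives}. By \eqref{E:CHI}, $|\nabla^2\psi|\lesssim r^{-1}+b$. Differentiating \eqref{E:HJ} three times gives $|L\nabla^3\psi|\lesssim(r^{-1}+b)|\nabla^3\psi|+\Lambda^C$ for $r\geq r_0$. Thus $|\nabla^3\psi|\leq\Lambda^{C_1}$ for $|x'-x_p'|\leq r/4$, with $C_1$ an absolute constant.

\smallskip
\noindent$\bullet$ \textbf{The full tensor}. After a translation, a linear change of coordinates that fixes $t$ and is $O(\delta)$-close to the identity, and a rotation, we may assume that $p=0$, that $g(p)=\eta$, and that the generator under consideration starts in the direction $e_3$. Let $\iota:=\int_{t_p}^tm\leq rm^*$. Along every generator, the quantities $g-\eta$, $\dot\gamma-\vartheta$, and $\gamma/r-\vartheta$ are $O(\iota)$. Since $S_t$ is $g$-orthogonal to $L$, its Euclidean normal is $\vartheta+O(\iota)$. So $\zeta:=\psi-\sqrt{r^2-|x'|^2}$ satisfies $|\zeta|/r+|\nabla\zeta|\lesssim\iota$. For the flat cone we have $\chi=a/r$, and so \eqref{E:CHI} yields
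\begin{equation}\label{E:ZETA}
\chi_{AB}-a_{AB}/r=-\mathsf n\,\p_A\p_B\zeta+O(m^*).
\end{equation}
By \eqref{E:TRACE}, $|a^{AB}\p_A\p_B\zeta|+|\zeta|/r^2\lesssim m^*+\delta$. The coefficients $a^{AB}$ are $O(\delta)$-close to those of the round sphere. For any fixed $q<\infty$ and $\Lambda$ large, the interior $W^{2,q}$ estimate therefore bounds the $L^q$ average of $\nabla^2\zeta$ over $|x'|\leq r/4$ by $C_q(m^*+\delta)$. We average over a disc of radius $\Lambda^{-C_1-1}r$ and use the crude bound to obtain, on our generator,
\[
|\nabla^2\zeta|\leq C_q\Lambda^{2(C_1+1)/q}(m^*+\delta).
\]
For $q$ large, this and \eqref{E:ZETA} improve \eqref{E:ROUND}.
\end{proof}

\subsection{The overlap of two cones}
Let $\beta$ be a smooth function on $\mathbb S^2$, supported within distance $\alpha$ of $e_3$. For a vertex $p$, we extend $\beta$ to the cone as a constant along each generator, and we view the result as a function $\beta_p(t,x')$ on the graph $\psi_p$. By Lemma~\ref{L:CONE}, $|\nabla\beta_p|\lesssim1/r$. Let $G_\varepsilon(y):=\varepsilon/(\varepsilon^2+y^2)$.

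\begin{lemma}[Overlap of thickened wave fronts]\label{L:OVERLAP}
Let $\kappa>0$. If $\alpha$ and $\delta$ are small depending on $\kappa$, then for any two vertices $p_1,p_2$, any later time $t$, and $0<\varepsilon<1/2$,
\[
\mathcal A(t):=\int G_\varepsilon(\psi_1-\psi_2)\,\frac{\beta_1^2\beta_2^2}{r_1r_2}\,dx'\lesssim\frac{\varepsilon^{-\kappa}}{\varepsilon+|t_{p_1}-t_{p_2}|}.
\]
Here the subscripts $1,2$ refer to the two vertices.
\end{lemma}

\begin{proof}
Assume that $r_2=r_1+\tau$ with $\tau\geq0$. The domain of integration has area $O(r_1^2)$. So $\mathcal A\lesssim r_1/(\varepsilon r_2)\lesssim1/(\varepsilon+\tau)$ for $r_1\leq\varepsilon$. For later times we derive a differential inequality.

Put $y:=\psi_1-\psi_2$, $G:=G_\varepsilon(y)$, and $g_i:=g(t,x',\psi_i)$. Note that $|g_1-g_2|\lesssim m|y|$. Subtracting the two equations \eqref{E:HJ}, we get
\[
(\p_t+\mathsf V\cdot\nabla)y=O(m|y|),\qquad \mathsf V:=\int_0^1\mathsf H_\pi\big(g_1,\nabla\psi_2+\varsigma\nabla y\big)\,d\varsigma .
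\]
Thus $(\p_t+\mathsf V\cdot\nabla)G=O(mG)$. On the support of $\beta_1\beta_2$, we have $\mathsf H_{\pi\pi}=-I+O(\alpha+\delta^{1/2})$. Also, by \eqref{E:CHI} and \eqref{E:ROUND},
\[
\nabla^2\psi_i=-r_i^{-1}\big(I+O(\alpha+\delta^{1/2})\big)+O(b).
\]
It follows that
\[
\Big|\dive\mathsf V-\frac1{r_1}-\frac1{r_2}\Big|\leq\frac{\kappa}{4r_1}+Cb .
\]
The function $\beta_i$ is transported with velocity $\mathsf H_\pi(g_i,\nabla\psi_i)$. Hence
\[
|(\p_t+\mathsf V\cdot\nabla)(\beta_1\beta_2)|\lesssim|\nabla y|/r_1+m|y|/r_2 .
\]
We now differentiate $\mathcal A$. The derivative of $1/(r_1r_2)$ cancels the main part of $\dive\mathsf V$. Using $G|y|\leq1$ and Young's inequality, we find that
\[
\mathcal A'\leq\Big(\frac{\kappa}{2r_1}+Cb\Big)\mathcal A+\frac{Cm}{r_2}+\frac{C}{r_1^2r_2}\int\widetilde\beta\,G|\nabla y|^2\,dx' .
\]
Here $\widetilde\beta\geq0$ is a cutoff, supported in both graph domains, that equals $1$ on the support of $\beta_1\beta_2$ and satisfies $|\nabla\widetilde\beta|\lesssim1/r_1$. The last integral equals
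\[
-\int\arctan(y/\varepsilon)\dive(\widetilde\beta\nabla y)\,dx'\lesssim r_1+r_1^2b .
\]
So the inhomogeneous terms are $O\big((r_1^{-1}+b)/(\varepsilon+\tau)\big)$ for $r_1\geq\varepsilon$. Gronwall's inequality, started at $r_1=\varepsilon$, finishes the proof.
\end{proof}

\subsection{Proof of Prop.~\ref{P:STR}}
Let $\mathbf T$ be the future unit normal to the slices $\{t=\mathrm{const}\}$, and let $\underline L:=2\mathbf T-L$. Since $\mathbf D\mathbf T=O(m)$, we have $\mathbf D_L\underline L=O(m)$, and the null expansion of $\underline L$ is $-\tr\chi+O(m)$. The null decomposition of the wave operator therefore reads
\[
\square_g\phi=-L\underline L\phi+\Delta_{S_t}\phi+\tfrac12\tr\chi\,(L\phi-\underline L\phi)+O(m|\p\phi|).
\]
By \eqref{E:ROUND}, this gives $L(\phi-r\underline L\phi)=r\square_g\phi-r\Delta_{S_t}\phi+O(rb|\p\phi|)$. We integrate over $S_t$ against the measure $r^{-2}dA$, whose logarithmic derivative along $L$ is $O(b)$. The term $\Delta_{S_t}\phi$ drops out. Integrating in $t$, we obtain
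\begin{equation}\label{E:KIRCHHOFF}
|\phi(p)|\lesssim\int_{t_p}^2\frac1r\int_{S_t}f\,dA\,dt+\|b\|_{L^2}\|\phi\|_{L^2L^\infty},\qquad f:=|\square_g\phi|+b|\p\phi| .
\end{equation}
The energy inequality, run backward from $t=2$, gives $\|f\|_{L^1L^2}\lesssim\|\square_g\phi\|_{L^2L^2}$.

Take $\varepsilon:=\Lambda^{-4}$ and $\kappa:=\epsilon/4$. With $*_3$ denoting convolution in $x^3$, we have
\[
f\lesssim G_{\varepsilon/2}*_3f+\varepsilon(\Lambda+b)\|\phi\|_{C^3}.
\]
The last term contributes $O(\Lambda^{-3}\|\phi\|_{C^3})$ to \eqref{E:KIRCHHOFF}. Choose $x_p$ measurably as a function of $t_p$, so that $|\phi(p)|=\|\phi(t_p)\|_{L^\infty}$. For fixed $t$, consider the operator
\[
(\mathcal M_tf)(t_p):=\frac1r\int\beta_p^2\,(G_{\varepsilon/2}*_3f)\big(x',\psi_p(t,x')\big)\,dx'
\]
from $L^2(\R^3)$ to $L^2([0,t])$. The kernel of $\mathcal M_t\mathcal M_t^*$ is $\pi\mathcal A(t)$. By Lemma~\ref{L:OVERLAP} and Schur's test, $\|\mathcal M_t\|^2\lesssim\Lambda^\epsilon\log\Lambda$. We cover $\mathbb S^2$ by finitely many rotated caps, take the $L^2$ norm of \eqref{E:KIRCHHOFF} in $t_p$, and use Minkowski's inequality in $t$. Since the last term in \eqref{E:KIRCHHOFF} can be absorbed, the proposition follows. \hfill$\qed$

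\section{The Strichartz estimate for the fluid}\label{S:FLUIDSTR}

We return to the setting of Subsect.~\ref{SS:SMALL}. This is the section in which the exponent $N_*(\sigma)$ appears.

\begin{proposition}[Improvement of the bootstrap assumption]\label{P:FLUIDSTR}
Under \eqref{E:BASE} and \eqref{E:BOOT}, we have $\|m\|_{L^2}\lesssim\dat$.
\end{proposition}

We prove the proposition in Subsect.~\ref{SS:SUM}, after two lemmas.

\subsection{Estimates near flow lines}
Let $\Upsilon(t,y)$ be the flow map of $v$. By \eqref{E:BOOT}, its Jacobian is comparable to $1$. Define
\[
z_\nu(y):=\sup_t|\Theta_\nu^\sharp(t,\Upsilon(t,y))|,\qquad
\mathcal Z_\nu(t,x)^2:=\int K_\nu(x-\Upsilon(t,y))\,z_\nu(y)^2\,dy .
\]
We integrate $\B\Theta^\sharp_\nu$ along the flow and use \eqref{E:ENERGY}, \eqref{E:CORRECTOR}, and Cauchy--Schwarz. For $\dat$ small, this gives
\begin{equation}\label{E:DOMINATE}
\sum_\nu\nu^{2\sigma-2}\|z_\nu\|_{L^2}^2\leq1,\qquad K_\nu*|\Theta_\nu|\lesssim\mathcal Z_\nu+m/\nu .
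\end{equation}
We measure how much of the transport part lies within distance $\rho$ of a point by
\[
d_\rho(t,x):=\sum_\nu\nu^{2\sigma-2}\int\Big\langle\frac{x-\Upsilon(t,y)}\rho\Big\rangle^{-2}z_\nu(y)^2\,dy\leq1 .
\]
This function changes by at most a bounded factor if $(t,x)$ moves by $O(\rho)$ or if $\rho$ is doubled.

\begin{lemma}[Sound does not linger near a flow line]\label{L:LOCALENERGY}
Let $\phi$ have spatial frequencies in $\lambda/4\leq|\xi|\leq4\lambda$. Set $E:=\|\p\phi\|_{L^\infty L^2}+\|\square_g\phi\|_{L^2L^2}$ and $\Phi:=K_\lambda*|\p\phi|$. Then for all $\rho>0$ and all $\nu$,
\begin{equation}\label{E:LOCALENERGY}
\iint d_\rho\,\Phi^2\,dx\,dt\lesssim\rho E^2,\qquad\iint\mathcal Z_\nu^2\,\Phi^2\,dx\,dt\lesssim\nu^{4-2\sigma}E^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:COMM}, a finite decomposition, and a rotation, we may assume that the frequencies of $\phi$ make an angle at most $\alpha$ with $\pm e_3$, where $\alpha$ is a small constant. Fix $y$, and let
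\[
I:=\sup_{\varsigma\in\R}\int_0^1\!\!\int|\p\phi|^2\big(t,x',\Upsilon^3(t,y)+\varsigma\big)\,dx'\,dt<\infty .
\]
We integrate the identity
\[
\square_g\phi\,\p_3\phi=\p_\mu(g^{\mu\kappa}\p_\kappa\phi\,\p_3\phi)-\tfrac12\p_3(g^{\mu\kappa}\p_\mu\phi\,\p_\kappa\phi)+O(m|\p\phi|^2)
\]
over $\{x^3>\Upsilon^3+\varsigma\}$. It shows that the flux through the moving plane is $O(E^2)$. The flux density is
\[
\tfrac12\big((\p_t\phi)^2+(\p_3\phi)^2-|\nabla_{x'}\phi|^2\big)+\dot\Upsilon^3\,\p_t\phi\,\p_3\phi+O(\dat|\p\phi|^2).
\]
Here $|\dot\Upsilon^3|\leq\bar v<1$, and $\nabla_{x'}\phi$ is the convolution of $\p_3\phi$ with a kernel of $L^1$ norm $O(\alpha)$. Hence $(1-\bar v)I\leq CE^2+C(\alpha^2+\dat)I$, and so $I\lesssim E^2$. The same bound holds with $\Phi$ in place of $|\p\phi|$. Integrating in $\varsigma$, we get $\iint\langle(x-\Upsilon(t,y))/\rho\rangle^{-2}\Phi^2\lesssim\rho E^2$. Both estimates follow upon integrating in $y$, with $\rho=1/\nu$ for the second.
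\end{proof}

\subsection{A smoothed metric and its good cubes}
Fix $0<\epsilon<\min\{N-N_*(\sigma),1/10\}$ and a large frequency $\lambda$. Set
\[
\mu:=\lambda^{\frac2{\sigma+1}},\qquad \ell\approx\lambda^{-\epsilon-\frac{3-\sigma}{\sigma+1}},
\]
with $\ell$ a power of $2$. These choices ensure that
\begin{equation}\label{E:NUMBERS}
\ell\lambda\mu^{1-\sigma}\approx\lambda^{-\epsilon},\qquad\ell^2\mu^{3-\sigma}\approx\lambda^{-2\epsilon},\qquad\mu^2\geq\lambda,\qquad\ell^{4/3}\gg1/\lambda .
\end{equation}
We keep the wave part up to frequency $\lambda$, but the transport part only up to frequency $\mu$:
\[
\widetilde U:=U_{\leq\mu}+\sum_{\mu<\nu\leq\lambda}W_\nu,\qquad\widetilde g:=g(\widetilde U),\qquad\mathcal Z_{\mathrm{hi}}:=\sum_{\mu<\nu\leq\lambda}\nu^{-1}\mathcal Z_\nu .
\]
By \eqref{E:WZ}, \eqref{E:DOMINATE}, and $\mu^2\geq\lambda$,
\begin{equation}\label{E:METRICERROR}
|g-\widetilde g|\lesssim m/\lambda+\mathcal Z_{\mathrm{hi}} .
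\end{equation}

\begin{definition}[Good cubes]
Let $Q\subset[0,\frac12]\times\R^3$ be a dyadic spacetime cube of side $\rho\leq\ell$, and let $(t_Q,x_Q)$ be the center of its bottom face. We put $Q^*:=[t_Q,t_Q+2\rho]\times\{|x-x_Q|\leq10\rho\}$. We call $Q$ \emph{good} if $d_\rho(t_Q,x_Q)\leq\ell^4\rho^{-3}$.
\end{definition}

\begin{lemma}[Strichartz estimate on a good cube]\label{L:CUBE}
Let $\phi$ be a component of $W_\lambda$, and let $\Phi=K_\lambda*|\p\phi|$. If $Q$ is good, then
\[
\|\phi\|^2_{L^2L^\infty(Q)}\lesssim\lambda^{\epsilon}\rho\iint_{Q^*}\Big\{|\square_g\phi|^2+\big(m^2+\lambda^2\mathcal Z_{\mathrm{hi}}^2+\rho^{-2}\big)\Phi^2\Big\}\,dx\,dt+\dat^2\lambda^{-10}.
\]
\end{lemma}

\begin{proof}
We verify \eqref{E:HYP} for $\widetilde g$ on $Q^*$, rescaled to unit size. In this proof, $\lessapprox$ hides powers of $\log\lambda$.

By the equations, the derivatives $\p^kU$ with $1\leq k\leq3$ are $O(\dat)$ in $L^\infty H^{-2}$. Hence $\|\widetilde g\|_{C^3}+\dat^{-1}\|\phi\|_{C^3}\ll\Lambda:=\lambda^{C_0}$ for some absolute $C_0\geq10$. By \eqref{E:WZ}, we have $|\p\widetilde U|\lessapprox m$ and $|\nabla\p\widetilde U|\lesssim\lambda m$. By \eqref{E:WZ} and Bernstein's inequality, $\widetilde U$ is uniformly $C^{1/2}$ in spacetime. So after rescaling, both the oscillation of $\widetilde g$ and $\|\p\widetilde g\|_{L^2L^\infty}$ are $\lessapprox\rho^{1/2}\lesssim\lambda^{-\epsilon/2}$.

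Next, \eqref{E:BOXW}--\eqref{E:LOW} and \eqref{E:METRICERROR} give
\begin{equation}\label{E:BOXG}
|\square_{\widetilde g}\widetilde g|\lessapprox1+m^2+\rho^{-1}+\sum_{1/\rho<\nu\leq\mu}\nu\mathcal Z_\nu+\lambda m\mathcal Z_{\mathrm{hi}} .
\end{equation}
Here we bounded $K_\nu*|\Theta_\nu|$ by $C$ for $\nu\leq1/\rho$, and by \eqref{E:DOMINATE} otherwise. Let $\gamma$ be a null geodesic of $\widetilde g$ in $Q^*$. Its velocity is almost constant and of length close to $1$, while $|\dot\Upsilon|\leq\bar v$. Therefore $\int_\gamma K_\nu(x-\Upsilon(t,y))\,dt\lesssim\nu^2$. If $\nu\rho\geq1$, this improves by the factor $\langle(x_Q-\Upsilon(t_Q,y))/\rho\rangle^{-2}$, because of the decay of $K_\nu$. Thus
\[
\int_\gamma\mathcal Z_{\mathrm{hi}}^2\,dt\lesssim\mu^{2-2\sigma},\qquad\int_\gamma\mathcal Z_\nu^2\,dt\lesssim\nu^{4-2\sigma}d_\rho(t_Q,x_Q)\quad\text{for }\nu\rho\geq1 .
\]
Since $Q$ is good, \eqref{E:BOXG}, Cauchy--Schwarz, and \eqref{E:NUMBERS} imply that
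\[
\rho\int_\gamma|\square_{\widetilde g}\widetilde g|\,dt\lessapprox\rho+\rho^{3/2}\mu^{3-\sigma}(\ell^4\rho^{-3})^{1/2}+\rho\lambda\mu^{1-\sigma}\lesssim\lambda^{-\epsilon}.
\]
The left side is the rescaled form of the third quantity in \eqref{E:HYP}. Finally, a linear change of coordinates that fixes $t$ and is $O(\dat)$-close to the identity turns $\widetilde g(t_Q,x_Q)$ into $\eta$. So \eqref{E:HYP} holds with $\delta=\lambda^{-\epsilon/3}$.

We apply Prop.~\ref{P:STR} to $\chi_Q\phi$, where $\chi_Q$ is a cutoff that equals $1$ on $Q$ and is supported in $\{t<t_Q+2\rho,\ |x-x_Q|\leq2\rho\}$. By frequency localization, $\lambda|\phi|+|\p\phi|+\lambda^{-1}|\nabla\p\phi|\lesssim\Phi$. If $\rho\geq1/\lambda$, then \eqref{E:METRICERROR} gives
\[
|\square_{\widetilde g}(\chi_Q\phi)|\lesssim|\square_g\phi|+(m+\lambda\mathcal Z_{\mathrm{hi}}+\rho^{-1})\Phi ,
\]
and undoing the scaling proves the lemma. If $\rho<1/\lambda$, a case that we will not use, the lemma is to be read with $\rho^{-4}\lambda^{-2}$ in place of $\rho^{-2}$, and the proof is the same.
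\end{proof}

\subsection{Proof of Prop.~\ref{P:FLUIDSTR}}\label{SS:SUM}
Let $\phi$ be a component of $W_\lambda$. By Prop.~\ref{P:WAVE}, the quantity $E$ of Lemma~\ref{L:LOCALENERGY} satisfies $E\lesssim\dat\lambda^{1-N}$. Since $d_\rho\leq1$, every cube of side at most $\ell^{4/3}$ is good. So the maximal good cubes tile $[0,\frac12]\times\R^3$, and their sides satisfy $1/\lambda\leq\rho\leq\ell$. We sum Lemma~\ref{L:CUBE} over these cubes. For each $\rho$, the sets $Q^*$ have bounded overlap.

By \eqref{E:LOCALENERGY} and \eqref{E:NUMBERS}, the terms other than $\rho^{-2}\Phi^2$ contribute at most
\[
C\lambda^\epsilon\ell\,(1+\lambda^2\mu^{2-2\sigma})E^2\lesssim\lambda^\epsilon\ell^{-1}E^2 .
\]
For $\rho=\ell$, the term $\rho^{-2}\Phi^2$ obeys the same bound. If $\rho<\ell$, then the parent of $Q$ is not good, and so $d_\rho\gtrsim\ell^4\rho^{-3}$ on $Q^*$. By \eqref{E:LOCALENERGY}, these cubes contribute at most
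\[
C\lambda^\epsilon\sum_{\rho<\ell}\rho^2\ell^{-4}\iint d_\rho\Phi^2\lesssim\lambda^\epsilon\sum_{\rho<\ell}\rho^3\ell^{-4}E^2\lesssim\lambda^\epsilon\ell^{-1}E^2 .
\]
Because we take a supremum in $x$, the error $\dat^2\lambda^{-10}$ needs to be counted only once for each of the $O(\lambda)$ dyadic time intervals. The interval $[\frac12,1]$ is handled by reversing time. Since $\frac{3-\sigma}{2(\sigma+1)}=N_*(\sigma)-2$, we have shown that
\[
\lambda\|W_\lambda\|_{L^2L^\infty}\lesssim\dat\,\lambda^{\epsilon+N_*(\sigma)-N}.
\]
For bounded $\lambda$, this is just Bernstein's inequality. Also, $\lambda\|Z_\lambda\|_{L^\infty}\lesssim\|\Theta_\lambda\|_{L^\infty}\lesssim\dat\lambda^{5/2-\sigma}$. Summing in $\lambda$ and using $|\p_tU|\lesssim|\nabla U|$, we obtain the proposition. \hfill$\qed$

\section{Local well-posedness}\label{S:WP}

In this section, we prove Theorem~\ref{T:WP}. After decreasing $N_0$ and $\sigma_0$, we may assume that they satisfy \eqref{E:BASE}. We write $X_0:=X^{N_0,\sigma_0}$.

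\subsection{Small smooth data}
Let $\mathring U$ be smooth on $\R^3$, with $\dat=\|\mathring U-\Ub\|_{X_0}$ small. Consider the set of $\varsigma\in[0,1]$ for which the datum $\Ub+\varsigma(\mathring U-\Ub)$ has a smooth solution on $[0,1]$ with $\|m\|_{L^2}\leq1$ and $|U-\Ub|\leq\dat^{1/2}$. This set is closed, because Prop.~\ref{P:ENERGY} bounds all Sobolev norms. It is open, because Props.~\ref{P:ENERGY} and \ref{P:FLUIDSTR} improve both inequalities. So the solution with datum $\mathring U$ exists on $[0,1]$, and $\|U-\Ub\|_{L^\infty}+\|m\|_{L^2}\lesssim\dat$.

\subsection{Large smooth data}
Let $\mathring U$ be smooth on $\Sigma$, with values in $\mathfrak K$. Let $\{x_j\}$ be a lattice of spacing $T/2$. Let $\chi\in C_c^\infty(\R^3)$ equal $1$ on a ball whose radius is large compared with the propagation speeds near $\mathfrak K$. Set
\[
\mathring U^j(x):=\mathring U(x_j)+\chi(x)\big(\mathring U(x_j+Tx)-\mathring U(x_j)\big).
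\]
By scaling and Morrey's inequality, the $H^{N_0}$ norm of $\mathring U^j-\mathring U(x_j)$ is $O(T^{1/2})$. Next, $\mathsf D(\nabla)\mathring U^j$ is the sum of $T\chi\mathring\Theta(x_j+T\,\cdot)$ and a term containing $\nabla\chi$. The first is $O(T)$ in $H^{\sigma_0-1}$, since $\sigma_0-1>3/2$. The second is $O(T^{1/2})$ in $H^{N_0}\subset H^{\sigma_0-1}$. These bounds are linear in the norms of $\mathring U-\Ub$ and $\mathring\Theta$ on a unit ball about $x_j$, and those norms are square-summable in $j$.

For $T$ small, depending on $\mathfrak K$ and $\|\mathring U-\Ub\|_{X_0}$, the previous subsection applies to every $\mathring U^j$. By finite speed of propagation, the smooth solution $U$ agrees with the rescaled solution $U^j$ on $[0,T]\times\{|x-x_j|\leq T\}$ for as long as it exists. So $U$ stays in a fixed compact subset of $\mathcal H$, and summing in $j$ bounds $\|\p U\|_{L^2L^\infty}$. By Prop.~\ref{P:ENERGY}, $U$ exists on $[0,T]$, and for every weight $e$,
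\begin{equation}\label{E:FINAL}
\sup_{[0,T]}\|U-\Ub\|_{X_e^{N,\sigma}}\lesssim\|\mathring U-\Ub\|_{X_e^{N,\sigma}} .
\end{equation}

\subsection{Rough data}
For two solutions with $\p U,\p U'\in L^1L^\infty$, the symmetrizer gives the usual estimate
\begin{equation}\label{E:DIFFERENCE}
\|U-U'\|_{L^\infty L^2}\leq C\exp\big(C\|(\p U,\p U')\|_{L^1L^\infty}\big)\|U(0)-U'(0)\|_{L^2}.
\end{equation}
This proves uniqueness. The rest is a frequency envelope argument in the spirit of \cite{Tao}. A convergent sequence in $X^{N,\sigma}$ is bounded in $X_e^{N,\sigma}$ for some weight with $e_\nu\to\infty$. We apply this to the smooth data $\mathring U_{\leq\nu}$. By \eqref{E:DIFFERENCE}, the solutions converge in $C([0,T],L^2)$. By \eqref{E:FINAL}, their high-frequency tails are uniformly small in $X^{N,\sigma}$. Hence they converge in $C([0,T],X^{N,\sigma})$. The limit is a solution, and it inherits \eqref{E:FINAL} and the bound for $\|\p U\|_{L^2L^\infty}$. The same reasoning, applied to an arbitrary convergent sequence of data, gives continuous dependence. \hfill$\qed$

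\section{Ill-posedness}\label{S:IP}

In this section, we prove Theorem~\ref{T:IP}. Under its hypotheses, one of the following holds: $\sigma\geq5/2$ and $N<N_*(\sigma)$; or $\sigma<5/2$; or $N\geq2$ and $\sigma>N+1$. The first case is the main one. We may assume that $\varepsilon$ is small. Throughout, $\chi$ is a cutoff with $0\leq\chi\leq1$ that equals $1$ on the unit ball and is supported in the ball of radius $2$.

\subsection{Stability of approximate solutions}
\begin{lemma}[Relative entropy estimate]\label{L:RELENT}
There are a neighborhood $\mathcal N$ of $\Ub$ and a constant $C$ with the following property. Let $U\in\Ub+C([0,T],H^N)$, $N>3/2$, be a solution with $s(0)\equiv\bar s$. Let $U^{\mathrm{app}}$ be a smooth field with entropy $\bar s$ that solves \eqref{E:SYSTEM} up to an error $\mathcal R$. If both take values in $\mathcal N$, then
\[
\|U-U^{\mathrm{app}}\|_{L^\infty L^2}\leq C\exp\big(C\|\p U^{\mathrm{app}}\|_{L^1L^\infty}\big)\big(\|(U-U^{\mathrm{app}})(0)\|_{L^2}+\|\mathcal R\|_{L^1L^2}\big).
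\]
The same holds on any cone $\{|x-x_0|\leq R-Ct\}$.
\end{lemma}

\begin{proof}
Since $U$ is continuous and locally $H^1$ in spacetime, the chain rule applies to it. Let $n$ be the number density, so that $\p_hn=n/c^2$. The identity $\p_\kappa(nu^\kappa(s-\bar s)^2)=0$ shows that $s\equiv\bar s$. Thus $U$ solves the conservation laws for $nu^0$ and the momentum $\mathsf M=nu^0w$, and it also satisfies the conservation law for the energy. As a function of $(nu^0,\mathsf M)$, the energy density has Hessian $\mathrm{diag}(Hc^2/n,\,I/(nH))$ at a state at rest. So it is a strictly convex entropy near $\Ub$. The same is true in the non-relativistic case. The lemma is now the relative entropy inequality of Dafermos and DiPerna \cite[Chapter~5]{D}, in which the error adds a term $O(|\mathcal R||U-U^{\mathrm{app}}|)$.
\end{proof}

We will apply the lemma to solutions that are assumed bounded in $H^N$, with $U^{\mathrm{app}}-\Ub\to0$ in $L^2\cap L^\infty$ and with right-hand side tending to $0$. Interpolation and continuity in $t$ then keep $U$ inside $\mathcal N$. Our data will equal $\Ub$ outside a small ball. By the local form of the lemma, the solutions have the same property for short times, so we may take $\Sigma=\R^3$.

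\subsection{Sound trapped in a vortical waveguide}
\begin{proposition}[Norm inflation below the curve]\label{P:GUIDE}
Let $\sigma\geq5/2$, $3/2<N<N_*(\sigma)$, and $\varepsilon>0$. There is a smooth datum with entropy $\bar s$, equal to $\Ub$ for $|x|\geq\varepsilon$ and with $\|\mathring U-\Ub\|_{X^{N,\sigma}}\leq\varepsilon$, that has no solution in $\Ub+C([0,\varepsilon],H^N)$ with $\sup_t\|U-\Ub\|_{H^N}\leq1/\varepsilon$.
\end{proposition}

\begin{proof}
Near $\Ub$, we use $V=(V_0,w)$ as the unknown. By \eqref{E:BERNOULLI} and the first equation in \eqref{E:EULER}, or its non-relativistic analog, the isentropic equations are equivalent to
\begin{equation}\label{E:ISENTROPIC}
\p_tw-\nabla V_0+\omega\times v=0,\qquad g^{\alpha\beta}(V)\p_\alpha V_\beta=0 .
\end{equation}
We rescale $t$ so that $g=\eta$ at the constant state $\overline V$. Let $\xi:=d(x^3-t)$ and $\Gamma(V):=g^{\alpha\beta}(V)\xi_\alpha\xi_\beta$. At $\overline V$, we have $\Gamma=0$, and $d\Gamma$ is twice the differential of the speed $a_+(\cdot,e_3)$. In the original units and for $v$ parallel to $e_3$, this speed is $(v^3+c)/(1+cv^3)$. Hence
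\[
\gamma_3:=\p_{w_3}\Gamma(\overline V),\qquad\gamma:=d\Gamma(\overline V)\cdot\xi
\]
are nonzero multiples of $1-c^2$ and $1-c^2+c\,\p_hc$, respectively. If $c=1$ at $\Ub$, then $\p_hc=0$ there. So genuine nonlinearity gives $\gamma\neq0$ and $\gamma_3\neq0$. In the non-relativistic case the speed is $v^3+c$, and the conclusion is the same.

We split the rest of the proof into several pieces. Until the last one, we assume that $N\geq2$, so that $\sigma<3$.

\smallskip
\noindent$\bullet$ \textbf{A steepening profile}. We use variables $(X,Y)\in\R^2\times\R$. Let $B(z,X,Y)$ solve Burgers' equation $\p_zB+B\p_YB=0$, with nonzero datum $\chi(X)B_0(Y)\in C_c^\infty$ of norm at most $1$ in $L_X^2H_Y^N$. The $H^N_Y$ norm blows up at the same time for all $|X|\leq1$, and no earlier for other $X$. So given $R>0$, we can fix a time $z_1$ before the blowup and a number $k_1$ such that
\begin{equation}\label{E:STEEP}
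\big\|\min\{|D_Y|,k_1\}^NB(z_1)\big\|_{L^2}>3R .
\end{equation}
Let $B^\flat:=(\chi(D_Y/k)-\chi(kD_Y))B$. As $k\to\infty$, uniformly on $[0,z_1]$, we have $B^\flat\to B$ in $L^2$, $\p_YB^\flat\to\p_YB$ in $L^\infty$, and $\p_zB^\flat+B^\flat\p_YB^\flat\to0$ in $L^2$.

\smallskip
\noindent$\bullet$ \textbf{A periodic system of lenses}. For a function $\kappa(\tau)$, set
\[
\mathcal L_\kappa:=\p_\tau+\tfrac12\p_Y^{-1}\Delta_X+\tfrac12\kappa|X|^2\p_Y .
\]
At frequency $k'$ in $Y$, the equation $\mathcal L_1\phi=0$ is the Schr\"odinger equation with Hamiltonian $-\frac1{2k'}\Delta_X+\frac{k'}2|X|^2$, whose eigenvalues are integers. So its unitary propagator $\mathcal S(\vartheta)$ is $2\pi$-periodic. The functions $\mathcal S(\vartheta)B^\flat(z)$ and their $Y$-antiderivatives are Schwartz, smoothly in $(\vartheta,z)$.

Let $J$ be large and $\varsigma>0$ small. Define $\varrho,\vartheta,z,\kappa$ as functions of $\tau$ by
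\[
\varrho=e^{-J(1-\cos\vartheta)},\qquad\dot\vartheta=\varrho^{-2},\qquad\dot z=\varsigma/\varrho,\qquad\kappa=\varrho^{-4}-\ddot\varrho/\varrho,
\]
with $\vartheta(0)=z(0)=0$. The function $\kappa$ is smooth, periodic, and independent of $\varsigma$. The classical lens transform
\[
(\mathcal Tf)(\tau,X,Y):=\varrho^{-1}f\Big(\tau,\frac X\varrho,\,Y+\frac{\dot\varrho}{2\varrho}|X|^2\Big)
\]
is an isometry of $L^2_{X,Y}$. A direct computation shows that
\[
\mathcal L_\kappa\mathcal Tf=\mathcal T\big\{\p_\tau f+\tfrac12\varrho^{-2}(\p_Y^{-1}\Delta_X+|X|^2\p_Y)f\big\}.
\]
We define
\[
\phi:=\mathcal T\{\mathcal S(\vartheta)B^\flat(z)\},\qquad\mathsf e:=\mathcal L_\kappa\phi+\varsigma\phi\,\p_Y\phi .
\]
Then $\|\mathsf e\|_{L^2}=\dot z\,E_1(\vartheta,z)$ and $\varsigma\|\p_Y\phi\|_{L^\infty}=\dot z\,E_2(\vartheta,z)$, where
\[
E_1:=\|\mathcal S\p_zB^\flat+(\mathcal SB^\flat)\p_Y(\mathcal SB^\flat)\|_{L^2},\qquad E_2:=\|\p_Y\mathcal SB^\flat\|_{L^\infty}
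\]
are continuous, periodic in $\vartheta$, and independent of $J$ and $\varsigma$.

Let $\tau_1$ be the last time at which $\vartheta\in2\pi\mathbb Z$ and $z\leq z_1$. Then $\tau_1\leq C_J/\varsigma$, $\phi(0)=B^\flat(0)$, and $\phi(\tau_1)\to B^\flat(z_1)$ as $\varsigma\to0$. Since $dz=\varsigma\varrho\,d\vartheta$, we have
\[
\lim_{\varsigma\to0}\int_0^{\tau_1}E_i\,\dot z\,d\tau=\int_0^{z_1}\frac{\int_0^{2\pi}E_i(\vartheta,z)\varrho\,d\vartheta}{\int_0^{2\pi}\varrho\,d\vartheta}\,dz .
\]
As $J\to\infty$, the right side tends to $\int_0^{z_1}E_i(0,z)\,dz$. So given $\epsilon_1>0$, we can fix first $k$ and then $J$ such that, for all small $\varsigma$,
\begin{equation}\label{E:PROFILE}
\int_0^{\tau_1}\|\mathsf e\|_{L^2}\,d\tau+\|\phi(\tau_1)-B(z_1)\|_{L^2}\leq\epsilon_1,\qquad\int_0^{\tau_1}\varsigma\|\p_Y\phi\|_{L^\infty}\,d\tau\leq C_B .
\end{equation}
The constant $C_B$ depends on $B$ and $z_1$, but \emph{not on $\epsilon_1$}.

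\smallskip
\noindent$\bullet$ \textbf{The scales}. Fix $\sigma<\sigma'<\sigma_1<3$ with $N<N_*(\sigma_1)$. The width $\delta$ of the guide will tend to $0$, with all earlier choices fixed. Set
\begin{gather*}
\lambda:=\delta^{-\frac{\sigma_1+1}2},\qquad t_0:=\lambda\delta^2=\delta^{\frac{3-\sigma_1}2},\qquad a:=(\lambda\delta)^{-2}=\delta^{\sigma_1-1},\\
\tau:=t/t_0,\qquad X:=x'/\delta,\qquad Y:=\lambda(x^3-t).
\end{gather*}
With $c_1$ a small constant, we define the amplitude $A$ by
\[
|A|:=c_1\varepsilon\lambda^{\frac12-N}\delta^{-1},\qquad\varsigma:=\tfrac12\gamma A\lambda t_0>0 .
\]
Then $A\to0$, and $\varsigma\lesssim t_0^{1/2}\to0$ because $N\geq2$. On the other hand, $\lambda|A|=c_1\varepsilon\lambda^{N_*(\sigma_1)-N}\to\infty$. The final time $t_1:=t_0\tau_1\lesssim(\lambda|A|)^{-1}$ therefore tends to $0$. From now on, $\epsilon>0$ is a sufficiently small exponent, and $\lessapprox$ hides factors of $\lambda^{C\epsilon}$.

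\smallskip
\noindent$\bullet$ \textbf{The waveguide}. Let $V^{\mathrm{gd}}$ be the isentropic solution with initial data $h=\bar h$ and
\[
w=(-\nabla_{x'}\p_3\Psi,\ \Delta_{x'}\Psi),\qquad
\Psi:=\frac{a\delta^2}{16\gamma_3}\,\kappa(x^3/t_0)\,|X|^4\,\chi\big(\tfrac12\lambda^{-\epsilon}X\big)\,\chi(4x^3/\varepsilon).
\]
This field is divergence-free, with $|w_3|\lessapprox a$ and $|w_1|+|w_2|\lessapprox a\delta/t_0=a^{3/2}$. Moreover,
\begin{equation}\label{E:POTENTIAL}
\gamma_3w_3=a\,\kappa(x^3/t_0)|X|^2\qquad\text{for }|X|\leq2\lambda^\epsilon,\ |x^3|\leq\varepsilon/4 .
\end{equation}
We have $\|w\|_{H^{\sigma'}}\lessapprox a\delta^{1-\sigma'}=\delta^{\sigma_1-\sigma'}$, and $\sigma'>5/2$. By the classical theory, $V^{\mathrm{gd}}$ exists on $[0,1]$ and tends to $\overline V$ in $L^\infty H^{\sigma'}$. In particular, $|\p V^{\mathrm{gd}}|\lesssim1$.

The guide is almost stationary. At $t=0$, $h$ is constant and $\dive w=0$, so $\p_tV^{\mathrm{gd}}$ is a smooth matrix function of $w$ applied to $w\cdot\nabla w$. The latter has size $\lessapprox a^2/t_0$ and varies on the scale $\delta$ in a tube of width $\lessapprox\delta$. Its $H^{3/2+\epsilon}$ norm is thus $\lessapprox a^2t_0^{-1}\delta^{-1/2}$. Now $\p_tV^{\mathrm{gd}}$ solves the linearized system, which propagates $H^{3/2+\epsilon}$ bounds since $3/2+\epsilon\leq\sigma'-1$. Therefore
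\begin{equation}\label{E:STATIONARY}
\lambda\|V^{\mathrm{gd}}(t)-V^{\mathrm{gd}}(0)\|_{L^\infty}\lessapprox\lambda a^2t_0^{-1}\delta^{-1/2}=\delta^{2\sigma_1-\frac92}.
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{The approximate solution}. Set
\[
V^{\mathrm{app}}:=V^{\mathrm{gd}}+d\varphi,\qquad\varphi:=A\lambda^{-1}\chi\big(\lambda^{-\epsilon}(X,Y)\big)\,\p_Y^{-1}\phi .
\]
Since $\p_Y^{-1}\phi$ is Schwartz, the cutoff produces only errors that are $O(\lambda^{-\infty})$. We have $d\varphi=A\phi\,\xi+O(|A|a^{1/2})$. The wave $d\varphi$ carries no vorticity, and its initial $H^N$ norm is at most $Cc_1\varepsilon+o(1)$. So for $c_1$ small, the datum $V^{\mathrm{app}}(0)$ has the required size and support.

We insert $V^{\mathrm{app}}$ into \eqref{E:ISENTROPIC}. The first equation holds up to an error $O(|\p V^{\mathrm{gd}}||d\varphi|)$. In the second, \eqref{E:POTENTIAL} gives
\begin{align*}
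g^{\alpha\beta}(V^{\mathrm{app}})\p_\alpha V_\beta^{\mathrm{app}}&=\square_\eta\varphi+\lambda A\,\Gamma(V^{\mathrm{app}})\p_Y\phi+\cdots\\
&=\frac A{t_0}\big(2\p_\tau\phi+\p_Y^{-1}\Delta_X\phi\big)+\lambda A\big(a\kappa(\tau)|X|^2+\gamma A\phi\big)\p_Y\phi+\cdots=\frac{2A}{t_0}\,\mathsf e+\cdots .
\end{align*}
Each omitted term is bounded by $|A|$, times a rapidly decaying function of $(X,Y)$, times one of the following rates:
\begin{itemize}
\item $O(1)$, from the terms $O(|\p V^{\mathrm{gd}}||d\varphi|)$;
\item $\lessapprox a/t_0=\delta^{(3\sigma_1-5)/2}$, from $\p_\tau^2\varphi$, from $\kappa(x^3/t_0)-\kappa(\tau)$, and from terms quadratic in the guide, including $V_0^{\mathrm{gd}}(0)-\overline V_0$;
\item $\lessapprox a/\delta=\lambda a^{3/2}=\delta^{\sigma_1-2}$, from $w_1,w_2$ and from the guide multiplying the other components of $\p^2\varphi$;
\item RHS~\eqref{E:STATIONARY}, from the motion of the guide;
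\item $O\big(\lambda|A|(|A|+a^{1/2})\big)$, from the remaining terms that are nonlinear in $\varphi$.
\end{itemize}
All of these rates are $o(\lambda|A|)$, while $t_1\lesssim(\lambda|A|)^{-1}$. So by \eqref{E:PROFILE}, on $[0,t_1]$,
\[
\|\mathcal R\|_{L^1L^2}\leq(C\epsilon_1+o(1))\,|A|\delta\lambda^{-1/2},\qquad\|\p V^{\mathrm{app}}\|_{L^1L^\infty}\leq CC_B+o(1),
\]
where $C$ depends only on the equation of state and $\Ub$.

\smallskip
\noindent$\bullet$ \textbf{Conclusion}. Suppose that there is a solution $V$ as in the statement. Note that $|A|\delta\lambda^{-1/2}=c_1\varepsilon\lambda^{-N}$. By Lemma~\ref{L:RELENT} and \eqref{E:PROFILE}, at time $t_1$,
\[
\|w_3-w_3^{\mathrm{gd}}-AB(z_1,X,Y)\|_{L^2}\leq(C_B'\epsilon_1+o(1))\,c_1\varepsilon\lambda^{-N},
\]
with $C_B'$ independent of $\epsilon_1$. We apply the multiplier $\min\{|D_3|,k_1\lambda\}^N$ and use \eqref{E:STEEP}. If $\epsilon_1$ was chosen with $k_1^NC_B'\epsilon_1\leq R$, then for small $\delta$ we get $\|w(t_1)\|_{H^N}\geq c_1\varepsilon R$. For $R$ large, this is a contradiction.

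\smallskip
\noindent$\bullet$ \textbf{The case $N<2$}. Here no guide is needed, as in \cite{L}. Take $\lambda=\delta^{-2}$, $t_0=1$, $a=\lambda^{-1}$, $V^{\mathrm{gd}}=\overline V$, and $\kappa=0$, and define $A$ and $\varsigma$ as before. Now $\varsigma\approx\lambda^{2-N}\to\infty$. Put $\phi:=B^\flat(\varsigma\tau)$ and $\tau_1:=z_1/\varsigma$. The term $\p_Y^{-1}\Delta_X\phi$ contributes $O(\tau_1)=o(1)$ to the integral of $\|\mathsf e\|_{L^2}$, so \eqref{E:PROFILE} holds. The term $\p_\tau^2\varphi$ has rate $O(\lambda A^2)$. The last two pieces of the proof then apply without change.
\end{proof}

\subsection{Proof of Theorem~\ref{T:IP}}
\noindent$\bullet$ \textbf{The case $\sigma\geq5/2$, $N<N_*(\sigma)$}. Part (A) is contained in Prop.~\ref{P:GUIDE}. For part (B), choose disjoint balls $D_j$ inside a small ball. Let $\chi_j\in C_c^\infty(\frac34D_j)$ equal $1$ on $\frac12D_j$, and let $C_j$ be its norm as a multiplier on $H^N$. Choose $\varepsilon_j\leq2^{-j}\varepsilon$ much smaller than the radius of $D_j$, with $1/\varepsilon_j\geq jC_j$. We place the datum of Prop.~\ref{P:GUIDE}, with parameter $\varepsilon_j$, at the center of $D_j$, and we add up these perturbations of $\Ub$.

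Suppose that the resulting datum has a solution in $\Ub+C([0,T],H^N)$. For a short time it takes values in $\mathcal N$. By the local form of Lemma~\ref{L:RELENT}, for large $j$ it equals $\Ub$ on $[0,\varepsilon_j]\times(\frac34D_j\setminus\frac12D_j)$. Hence $\Ub+\chi_j(U-\Ub)$ is a solution with the $j$th datum. Prop.~\ref{P:GUIDE} then gives $\sup_t\|U-\Ub\|_{H^N}\geq j$ for all large $j$, which is impossible.

\smallskip
\noindent$\bullet$ \textbf{The case $\sigma<5/2$}. The mechanism is incompressible mixing; compare \cite{Luo}. Let $(\rho,\vartheta)$ be polar coordinates in $x'$. Take $\Omega,f\in C_c^\infty(0,\infty)$ with $f\Omega'\not\equiv0$, and let $\chi_L:=\chi(x^3/L)$. Consider
\[
\mathsf v:=\chi_L\Omega(\rho)\,(-x^2,x^1,0)+\chi_Lf(\rho)\cos\big(\vartheta-t\chi_L\Omega(\rho)\big)e_3,\qquad
\mathsf p:=-\chi_L^2\int_\rho^\infty\rho'\,\Omega(\rho')^2\,d\rho' .
\]
The divergence of $\mathsf v$ is $O(1/L)$ and has mean zero in $\vartheta$. We remove it by adding an azimuthal field of size $O(1/L)$. On any fixed interval $[0,t_1]$, the resulting pair solves the incompressible Euler equations up to an error $O(1/L)$, and its derivatives are bounded uniformly in $L$. We have $\|\mathsf v(0)\|_{H^\sigma}\lesssim L^{1/2}$. Given $R$, the differential rotation lets us fix $t_1$ and $k_1$, independent of $L$, with $\|\min\{|D_{x'}|,k_1\}^\sigma\mathsf v(t_1)\|_{L^2}\geq2RL^{1/2}$.

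Let $a:=c_1\varepsilon L^{-1/2}\delta^{\sigma-3/2}$, and let $\bar H:=e^{\bar h}$, or $\bar H:=1$ in the non-relativistic case. Set
\[
U^{\mathrm{app}}:=(\bar h+a^2\mathsf p,\ \bar Ha\mathsf v,\ \bar s)(at/\delta,\,x/\delta).
\]
As $\delta\to0$, both $a$ and the final time $t_1\delta/a$ tend to $0$. The datum has norm at most $\varepsilon$, and the error in the equations is $O\big(a^2\delta^{-1}(L^{-1}+a)\big)$. Suppose that the solution obeys the bound in part (A). By Lemma~\ref{L:RELENT}, it is then within $C(L^{-1}+a)\,a\delta^{3/2}L^{1/2}$ of $U^{\mathrm{app}}$ in $L^2$, with $C$ independent of $L$ and $\delta$. We take $L$ large and then $\delta$ small. At the final time, the divergence-free part of $w$ has $H^\sigma$ norm $\gtrsim c_1\varepsilon R$. That norm is controlled by the $X^{N,\sigma}$ norm, so for $R$ large we have a contradiction.

\smallskip
\noindent$\bullet$ \textbf{The case $N\geq2$, $\sigma>N+1$}. Fix $N<N'<\sigma-1$. Let $(h^b,0,s^b)\in\Ub+C_c^\infty$ be a static solution, with constant pressure and nonconstant entropy, whose distance from $\Ub$ in $X^{N,\sigma}$ is at most $\varepsilon/2$. We change its initial velocity to $w=\lambda^{-N'-1}\nabla(f\sin\lambda x^1)$, where $f\in C_c^\infty$ and $f\p_1s^b\not\equiv0$. As $\lambda\to\infty$, this perturbation tends to $0$ in $X^{N,\sigma}$ and stays bounded in $X^{N',N'+1}$.

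By Theorem~\ref{T:WP}, the solutions obey uniform bounds in the latter space on a fixed time interval. In particular, $\|\nabla(s-s^b)\|_{L^\infty}\to0$ as $t\to0$, uniformly in $\lambda$. The $L^2$ estimate for the linearized system gives $\|\p_tU\|_{L^2}\lesssim\lambda^{1-N'}$. Integrating $\p_ts=-v\cdot\nabla s$ up to $t=\tau/\lambda$, we find that
\[
\|s(t)-s^b+t\,v(0)\cdot\nabla s^b\|_{L^2}\lesssim(\tau+o(1))\,t\lambda^{-N'} .
\]
The part of $v(0)\cdot\nabla s^b$ at frequencies above $\lambda/2$ has $L^2$ norm comparable to $\lambda^{-N'}$. So for a small fixed $\tau$, we get $\|s(t)-\bar s\|_{H^\sigma}\gtrsim\lambda^{\sigma-1-N'}\to\infty$. This completes the proof. \hfill$\qed$

\end{document}
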